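# Deterministic Approximate Counting of Knapsack Solutions in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that counts the solutions of a 0-1 knapsack instance with $n$ items to relative error $\varepsilon$ in time $\tilde O(n/\varepsilon^2)$. The best previous deterministic bound was $\tilde O(n^{2.4}/\varepsilon^{1.4})$, and it was open whether subquadratic time is possible. The algorithm applies to tail probabilities of arbitrary sums of independent, finitely supported random variables. It also gives deterministic near-linear approximation schemes for counting integer knapsack solutions and for the total variation distance between product distributions.

## 1. Introduction

In #Knapsack we are given nonnegative integers $w_1,\dots,w_n,T$ and must count the $x\in\{0,1\}^n$ with $\sum_i w_ix_i\le T$. The problem is #P-hard. The main known bounds for a $(1\pm\varepsilon)$-approximation are as follows.

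| Source | Type | Time |
|---|---|---|
| Dyer [4] | randomized | $\tilde O(n^{2.5}+n^2/\varepsilon^2)$ |
| Feng, Jin [5] | randomized | $\tilde O(n^{1.5}/\varepsilon^2)$ |
| Jin, Park, Saha (as reported in [3]) | randomized | $\tilde O(n/\varepsilon^2)$ |
| Chen, Ma, Mao, Zhang [3] | randomized | $O(n+\varepsilon^{-1-c})$ for any fixed $c>0$ |
| Gopalan et al. [8] | deterministic | $\tilde O(n^3/\varepsilon)$ |
| Gawrychowski, Markin, Weimann [7] | deterministic | $\tilde O(n^{2.5}/\varepsilon^{1.5})$ |
| Jin, Park, Saha [9] | deterministic | $\tilde O(n^{2.4}/\varepsilon^{1.4})$ |
| **This paper** | **deterministic** | $\tilde O(\min\{n/\varepsilon^2,\ n^{2.5}/\varepsilon\})$ |

Feng and Jin [5] asked whether a deterministic scheme can run in near-quadratic or even subquadratic time. Jin, Park and Saha [9] repeated the question and asked whether there is a barrier to time $n^{2-\Omega(1)}$. We show that near-linear time is possible.

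### Results

**Theorem 1.** Let $X_1,\dots,X_n$ be independent integer random variables, given by lists of values and probabilities of total length $N$. Suppose all probabilities are fractions with denominators at most $2^B$, where $B\ge1$. Given an integer $T$ and $\varepsilon\in(0,1/2]$, one can deterministically compute a $(1\pm\varepsilon)$-approximation of
$$F=\Pr[X_1+\dots+X_n\le T]$$
in time $\tilde O(N+n/\varepsilon^2)$. One can also do so in time $\tilde O(Nn^{1.5}/\varepsilon)$.

We use a word RAM with words of $\Omega(\log(N/\varepsilon))$ bits, in which $T$ and each input value fit in a word. The output is a floating-point number. The notation $\tilde O$ hides powers of $B$ and $\log(N/\varepsilon)$, but no dependence on the magnitudes of the values.

Taking $X_i$ uniform on $\{0,w_i\}$ gives $B=1$ and $N\le2n$.

**Corollary 2.** #Knapsack has a deterministic $(1\pm\varepsilon)$-approximation running in time $\tilde O(\min\{n/\varepsilon^2,\ n^{2.5}/\varepsilon\})$.

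For fixed $\varepsilon$ this is optimal up to logarithmic factors. The minimum is at most $n^{1.9}/\varepsilon^{1.4}$ and at most $n^{1.75}/\varepsilon^{1.5}$. So for every $\varepsilon$ it improves each deterministic bound in the table by a factor of at least $\sqrt n$, up to logarithmic factors. We do not match the $\varepsilon$-dependence of the randomized algorithm [3].

For the general problem of Theorem 1, Li and Shi [10] gave a deterministic scheme in an oracle model, with a time bound at least cubic in $n$. We obtain two further results.

**Theorem 3.** The number of integer vectors $x$ with $0\le x_i\le u_i$ and $\sum_i w_ix_i\le T$ can be $(1\pm\varepsilon)$-approximated deterministically in time $n\varepsilon^{-2}\,\mathrm{polylog}(nU/\varepsilon)$, where $U=\max_i u_i$.

**Theorem 4.** Let $P,Q$ be product distributions on $[q]^n$ whose marginal probabilities have denominators at most $2^B$. Their total variation distance can be $(1\pm\varepsilon)$-approximated deterministically in time $\tilde O(qn+n/\varepsilon^2)$.

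The best previous deterministic bounds we know are $\tilde O(n^{2.5}/\varepsilon^{1.5})$ for the first problem [7] and $\tilde O(qn^2/\varepsilon)$ for the second [6]. For the second, a randomized algorithm that is linear for fixed $\varepsilon$ was found recently [1].

### Approach

We start from the near-convexity method that Bringmann and Cassis [2] developed for the optimization version of Knapsack. Their functions lie within a small gap of concave functions, and the gap does not accumulate under convolution. In the region that matters, the functions share a common slope. Their Knapsack algorithm convolves along a binary tree and keeps only a window of square-root width at each node.

This plan carries over to counting. The function $T\mapsto\ln F$ is near-concave, with gap $O(B+\log n)$. After a common slope $\lambda$ is removed from all the distributions, logarithmic precision suffices. A tree node with $k$ variables then occupies only $\tilde O(\sqrt k)$ cells of width $1/\lambda$. If each cell held $\tilde O(1/\varepsilon)$ points, brute-force convolution at this node would cost $\tilde O(k/\varepsilon^2)$, which is the bound we want.

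The difficulty is that the errors of the $m$ nodes on a level add up. Earlier deterministic schemes therefore need accuracy about $\varepsilon/m$ at each node. Our main new tool, Lemma 7, sparsifies all nodes of a level together. It keeps $\tilde O(1/\varepsilon)$ points per cell and has total error $\varepsilon$.

The lemma chooses one scale $\rho$ for the whole level. Mass within distance $\rho$ of a few anchor points is compressed by matching moments. The remaining mass is only logarithmic in total, so ordinary rounding handles it. Because $\rho$ is the smallest scale with this property, the sum is anti-concentrated at scale $\rho$, and this makes the moment matching accurate.

Several ingredients are known:

- Removing the slope is exponential tilting, used for randomized #Knapsack by Jin, Park and Saha and in [3].
- Lemma 5 extends an argument given for Bernoulli variables in [3, §2.2]. That paper also separates a structured part from a sparse exceptional part, by different and randomized means.
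- Our anchors are a variant of the sum-approximations in [7, 8].
- The repeated halving is modelled on successive sampling [11].
- The moment matching combines Carathéodory's theorem with Lindeberg's replacement method.

## 2. Near-concavity and the common slope

Shift each $X_i$ so that its minimum is $0$, and adjust $T$. The case $T\le0$ is trivial, so let $T\ge1$. Add constant variables to make $n$ a power of two, and assume that $1/\varepsilon$ is a power of two.

Let $\mu_i$ be the law of $X_i$ restricted to $\{0,\dots,T\}$. Its total mass $|\mu_i|$ is at most $1$, and $\mu_i(0)\ge2^{-B}$. For $\lambda\ge0$ and real $t$ define
$$Z_i=\sum_x\mu_i(x)e^{-\lambda x},\qquad \pi_i(x)=\frac{\mu_i(x)e^{-\lambda x}}{Z_i},\qquad \Lambda(\lambda)=\lambda T+\sum_i\ln Z_i,$$
$$\varphi_t(s)=e^{\lambda(s-t)}\,\mathbf 1[s\le t].$$
Then $2^{-B}\le Z_i\le1$, $\ 0\le\varphi_t\le1$, and $\varphi_t(s+x)=\varphi_{t-s}(x)$. For measures $\nu_1,\dots,\nu_m$ write
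$$\Phi(\nu_1,\dots,\nu_m)=\int\varphi_T\,d(\nu_1*\dots*\nu_m).$$
Expanding the definitions gives, for every $\lambda$,
$$F=e^{\Lambda(\lambda)}\,\Phi(\pi_1,\dots,\pi_n).\tag{1}$$

**Lemma 5.** Let $\Lambda^*=\inf_{\lambda\ge0}\Lambda(\lambda)$. Then $\Lambda^*-\ln(4n2^B)\le\ln F\le\Lambda^*$.

For fixed measures $\mu_i$, the quantity $\Lambda^*$ is an infimum of linear functions of $T$. So the lemma says that $\ln F$ is near-concave in the sense of [2].

*Proof.* The upper bound follows from (1). For the lower bound it suffices to find one $\lambda$ with $\Phi(\pi_1,\dots,\pi_n)\ge2^{-B}/(4n)$.

Let $Y_i\sim\pi_i$ be independent and let $S=\sum_i Y_i$. If $\Pr[S\le T]\ge1/2$ at $\lambda=0$, we are done. Otherwise choose $\lambda$ with $\Pr[S\le T]=1/2$. This is possible because the probability is continuous in $\lambda$ and tends to $1$.

Take an independent copy $(Y_i')$ with sum $S'$. With probability $1/4$ we have $S\le T<S'$. Replace $Y_i$ by $Y_i'$ one coordinate at a time. For some $i$, the sum crosses $T$ upwards at step $i$ with probability at least $1/(4n)$. Hence, for $R=\sum_{j\ne i}Y_j$,
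$$\Pr[R\le T,\ Y_i'>T-R]\ge \frac1{4n}.$$
For each $r\le T$,
$$\Pr[Y_i'>T-r]\le \frac{e^{-\lambda(T-r)}}{Z_i}\le2^B\varphi_T(r)\Pr[Y_i=0].$$
Averaging over $R$ gives $1/(4n)\le2^B\,\mathbb E[\varphi_T(S)\mathbf 1[Y_i=0]]\le2^B\,\Phi(\pi_1,\dots,\pi_n)$. ∎

**Parameters.** For a sufficiently large absolute constant $c$, put
$$L=\lceil c\,(B+\log_2(N/\varepsilon))\rceil,\qquad\eta=2^{-L},\qquad\delta=\varepsilon/L^3.$$
The constants in our error bounds do not depend on $c$.

**Finding the slope.** The function $g(y)=\Lambda(y/T)$ is convex, with $g'(y)=1-\mathbb E[S]/T\in[-n,1]$. Since $g(0)\le0$ and $g(y)\ge y-nB$, its minimum over $y\ge0$ is attained in $[0,nB]$.

Bisect this interval, estimating $g'$ at each midpoint to within $1/(2nB)$.

- If the estimate has absolute value at most $1/(2nB)$, stop. By convexity, $g(y)\le\Lambda^*+1$.
- Otherwise the sign of $g'$ is known. Keep the half that contains a minimizer.

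Once the interval has length at most $1/n$, each of its points satisfies $g(y)\le\Lambda^*+1$.

Since $x/T\in[0,1]$ and $Z_i\ge2^{-B}$, all evaluations can use $O(L)$-bit numbers. So in time $\tilde O(N)$ we obtain $\lambda=y/T$, with $y$ an $O(L)$-bit dyadic rational, such that by (1) and Lemma 5
$$\Phi^*:=\Phi(\pi_1,\dots,\pi_n)\ge\frac{2^{-B}}{11n}.\tag{2}$$
Fix this $\lambda$ from now on. It remains to approximate $\Phi^*$.

## 3. Simultaneous sparsification

A *stored measure* is a measure on $\mathbb Z$ of total mass at most $1$ whose atoms have masses that are positive multiples of $\eta$. It is kept as a sorted list. A *cell* is a set $\{x\in\mathbb Z:\lfloor\lambda x\rfloor=k\}$ for an integer $k$.

Positions are always exact integers in $[0,nT]$. Arithmetic that combines them with $O(L)$-bit numbers takes $L^{O(1)}$ word operations.

### 3.1 Anchors

Let $\kappa$ be a nonzero stored measure supported in one cell. Scan its atoms from left to right. The first atom is an *anchor*. A later atom $x$ becomes an anchor if, for the most recent anchor $a$,
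$$\lambda(x-a)>\delta\qquad\text{or}\qquad\kappa((-\infty,x])>(1+\delta)\,\kappa((-\infty,a]).$$
The first condition holds at most $1/\delta$ times, and the second at most $\log_{1+\delta}(1/\eta)$ times. So there are $O(L/\delta)$ anchors.

Let $a(x)$ be the last anchor that is at most $x$. Every atom $x$ satisfies
$$\lambda(x-a(x))\le\delta,\qquad\kappa((a(x),x])\le\delta\,\kappa((-\infty,a(x)]).\tag{3}$$

**Lemma 6.** The following hold for every $\delta\le1/20$ and every real $t$.

(a) If an atom $x$ satisfies $a(x)\le t$ and $\lambda(t-x)\le\delta$, then $\kappa((a(x),x])\le3\delta\int\varphi_t\,d\kappa$.

(b) If $\kappa'$ is obtained by moving each atom $x$ to $a(x)$, then $\left|\int\varphi_t\,d\kappa'-\int\varphi_t\,d\kappa\right|\le3\delta\int\varphi_t\,d\kappa$.

*Proof.* (a) Every atom $x'\le a(x)$ has $x'\le t$ and $\lambda(t-x')\le\delta+1$. Thus $\varphi_t(x')\ge e^{-1-\delta}\ge1/3$. Now apply (3).

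(b) We always have $\varphi_t(a(x))\ge e^{-\delta}\varphi_t(x)$, which gives the lower bound. Also $\varphi_t(a(x))\le\varphi_t(x)$ unless $a(x)\le t<x$. If $x$ is the largest atom of this exceptional kind, then all such atoms lie in $(a(x),x]$. Part (a) bounds their mass, and $\varphi_t\le1$. ∎

### 3.2 The main lemma

**Lemma 7.** Let $\nu_1,\dots,\nu_m$ be stored measures with $M$ atoms in total. In deterministic time $(M+m)(L+\log(M+m))^{O(1)}$ one can compute stored measures $\nu_1',\dots,\nu_m'$ with the following properties.

(a) Each $\nu_v'$ is supported on atoms of $\nu_v$ and has $O(L^4/\delta)$ atoms in each cell.

(b) $\nu_v'(C)\le\nu_v(C)$ for every $v$ and every cell $C$.

(c) With $\Phi=\Phi(\nu_1,\dots,\nu_m)$,
$$|\Phi(\nu_1',\dots,\nu_m')-\Phi|\le O(L\delta)\,\Phi+O(L(M+m)\eta).$$

*Proof.* We use the following Chernoff bounds for a sum $K$ of independent indicators. If $\mathbb EK\le k$, then $\Pr[K>2k]\le e^{-k/3}$. If $\mathbb EK\ge k$, then $\Pr[K<k/2]\le e^{-k/8}$.

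**Step 1: choosing the scale.** For each $v$ and each occupied cell, let $A_0$ be the set of atoms of $\nu_v$ in that cell. For $j=0,1,\dots$, while $A_j\neq\emptyset$, do the following.

1. Compute the anchor map $a_j$ of the restriction $\nu_v|_{A_j}$, and put $d_j(x)=x-a_j(x)$.
2. Let $\rho_j$ be the least integer $r\ge0$ with $\nu_v\{x\in A_j:d_j(x)>r\}\le\nu_v(A_j)/2$.
3. Put $A_{j+1}=\{x\in A_j:d_j(x)>\rho_j\}$.

The mass at least halves in each round, so there are at most $L+1$ rounds. By (3) and the minimality of $\rho_j$,
$$\lambda\rho_j\le\delta,\qquad\nu_v\{x\in A_j:d_j(x)\ge\rho_j\}\ge\nu_v(A_j)/2.\tag{4}$$

Give each $x\in A_j\setminus A_{j+1}$ the *label* $\max(\rho_0,\dots,\rho_j)$. Let $f(r)$ be the total mass, over all $m$ measures, of atoms with label greater than $r$. Let $\rho$ be the least nonnegative integer with
$$f(\rho)\le16L.$$
It can be found by sorting the labels. It is zero or a label, so $\lambda\rho\le\delta$.

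Call an atom *far* if its label exceeds $\rho$, and *near* otherwise. A near atom $x\in A_j\setminus A_{j+1}$ has $d_j(x)\le\rho_j\le\rho$. Hence:

> (∗) For each $v$ and each cell, the near atoms are covered by $O(L^2/\delta)$ closed intervals of length $\rho$.

**Step 2: anti-concentration.** Let $Y_v$ be independent with laws $\nu_v$, with any missing mass placed at $+\infty$. Put $S=\sum_vY_v$ and $\varphi_T(+\infty)=0$, so that $\Phi=\mathbb E\varphi_T(S)$. Let $J_t=(t-\rho/2,\,t+\rho/2)$. We claim that if $\rho>0$, then
$$\Pr[S\in J_T]\le24\delta\,\Phi+(m+1)\eta.\tag{5}$$

Let $H_v$ be the set of atoms of $\nu_v$ with label at least $\rho$. By the minimality of $\rho$,
$$k:=\sum_v\nu_v(H_v)=f(\rho-1)>16L.$$
In a cell that meets $H_v$, the set $H_v$ coincides with $A_j$, where $j$ is the first index with $\rho_j\ge\rho$. In that cell put $G=\{x\in A_j:d_j(x)\ge\rho_j\}$. Let $G_v$ be the union of these sets over all such cells. By (4), $\sum_v\nu_v(G_v)\ge k/2$.

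Fix a real $t$ and a cell in which $G\cap J_t\ne\emptyset$. Let $x$ be the largest element of $G\cap J_t$. Then $a_j(x)\le x-\rho<t-\rho/2$, so $G\cap J_t\subseteq(a_j(x),x]$. Moreover $\lambda(t-x)\le\lambda\rho/2\le\delta$. Apply Lemma 6(a) to $\nu_v|_{A_j}$ and sum over cells:
$$\nu_v(G_v\cap J_t)\le3\delta\int_{H_v}\varphi_t\,d\nu_v\qquad\text{for all real }t.\tag{6}$$

Let $K_G$ and $K_H$ count the indices $v$ with $Y_v\in G_v$ and $Y_v\in H_v$, respectively. Use (6) with $t=T-\sum_{u\ne v}Y_u$; both sides vanish if this sum is infinite. Taking expectations and summing over $v$ gives
$$\mathbb E\big[K_G\,\mathbf 1[S\in J_T]\big]\le3\delta\,\mathbb E\big[K_H\,\varphi_T(S)\big].$$
The Chernoff bounds give $\Pr[K_G<k/4]\le e^{-k/16}\le\eta$ and $\Pr[K_H>2k]\le\eta$. Since $K_H\le m$,
$$\Pr[S\in J_T]\le\eta+\frac4k\cdot3\delta\,(2k\Phi+m\eta).$$
This proves (5).

**Step 3: compressing the near atoms.** If $\rho=0$, then by (∗) each cell has $O(L^2/\delta)$ near atoms, and we leave them unchanged. So suppose $\rho>0$, and put $\omega=\rho/(4(L+1))$.

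A *bin* is the intersection of a cell with an interval $[i\omega,(i+1)\omega)$, where $i\in\mathbb Z$. For $x$ in this bin, let $z(x)\in[0,1)$ be $x/\omega-i$ rounded down to a multiple of $\eta$. For each $v$ and each bin, apply the following operations to the near atoms of $\nu_v$ in the bin.

- While two atoms have the same value of $z$, move the mass of one onto the other.
- While more than $L$ atoms remain, take $L+1$ of them, with distinct $z$-values $z_0,\dots,z_L$ and masses $p_0,\dots,p_L$. Put
$$c_l=\prod_{l'\ne l}(z_l-z_{l'})^{-1},\qquad\theta=\min_{l:\,c_l>0}p_l/c_l.$$
Replace each $p_l$ by $p_l-\theta c_l$, and then round it down to a multiple of $\eta$.

The $c_l$ are the coefficients of an $L$-th divided difference, so $\sum_lc_lz_l^j=0$ for $0\le j<L$. In particular, some $c_l$ is positive. Each operation keeps the masses nonnegative and deletes at least one atom. Before rounding, it preserves the moments of $z$ of orders $0,\dots,L-1$. The rounding loses mass at most $(L+1)\eta$.

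There are at most $M$ operations, each costing $L^{O(1)}$ in exact rational arithmetic. By (∗), the near atoms of a cell occupy $O(L^3/\delta)$ bins. So $O(L^4/\delta)$ of them remain.

To bound the error, we enclose $\varphi_T$ between two smooth functions. Let $W$ be the sum of $L+1$ independent uniform variables on $[0,2\omega]$, so that $0\le W\le\rho/2$. Define
$$\psi^-(s)=\frac{\mathbb E\,\varphi_T(s+W)}{\mathbb E\,e^{\lambda W}},\qquad\psi^+(s)=\frac{\mathbb E\,\varphi_T(s-W)}{\mathbb E\,e^{-\lambda W}}.$$
Thus $\psi^\pm(s)$ is $e^{\lambda(s-T)}$ times a weighted average of the indicators $\mathbf 1[s\le T\pm W]$. It follows that
$$\psi^-\le\varphi_T\le\psi^+,\qquad\psi^+-\psi^-\le2\cdot\mathbf 1_{J_T}.\tag{7}$$

Averaging a continuous function $g$ over a sliding interval of length $2\omega$ produces a function whose derivative is at most $\|g\|_\infty/\omega$ in absolute value. One of our $L+1$ averages makes $\varphi_T$ continuous, and each of the others supplies one derivative. Both denominators above are at least $1/2$. Hence
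$$\|(\psi^\pm)^{(j)}\|_\infty\le2\omega^{-j}\qquad(0\le j\le L).$$

Fix $\psi\in\{\psi^-,\psi^+\}$, a real $s$, and a bin. The function $z\mapsto\psi(s+i\omega+\omega z)$ has its first $L$ derivatives bounded by $2$. Let $p$ be its Taylor polynomial of degree $L-1$ at $0$. For every $x$ in the bin,
$$|\psi(s+x)-p(z(x))|\le2\eta+2/L!\le4\eta.$$
So one operation changes $\int\psi(s+x)\,d\nu_v(x)$ by at most $8\eta+2(L+1)\eta$, uniformly in $s$.

The convolution of the other measures has mass at most $1$. Therefore all operations together change $\int\psi\,d(\nu_1*\dots*\nu_m)$ by $O(LM\eta)$.

Let $\Phi_1$ be the value of $\Phi$ after these operations, and let $S$ still denote the original sum. By (7), both $\Phi$ and $\Phi_1$ lie between
$$\mathbb E\psi^-(S)-O(LM\eta)\qquad\text{and}\qquad\mathbb E\psi^+(S)+O(LM\eta).$$
By (5) and (7),
$$|\Phi_1-\Phi|\le48\delta\,\Phi+O(L(M+m)\eta).\tag{8}$$

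**Step 4: compressing the far atoms.** Write the current $v$-th measure as $\zeta_v+\kappa_v$, where $\kappa_v$ is its far part. Then $\sum_v|\kappa_v|\le16L$. In each cell, compute the anchors of $\kappa_v$ and move every far atom to its anchor. Call the result $\kappa_v'$, and output $\nu_v'=\zeta_v+\kappa_v'$. Properties (a) and (b) and the time bound now follow from the construction.

Expand $\Phi_1$ as a sum over the set $I$ of indices that use $\kappa_v$ rather than $\zeta_v$. Lemma 6(b) holds for every threshold $t$. So replacing one $\kappa_v$ by $\kappa_v'$ multiplies each term with $v\in I$ by a factor in $[1-3\delta,1+3\delta]$. Each term with $|I|\le32L$ therefore changes by a factor $1\pm O(L\delta)$ in total.

Both before and after the replacement, the term for $I$ is at most $\prod_{v\in I}|\kappa_v|\prod_{v\notin I}(1-|\kappa_v|)$. By the Chernoff bound, the terms with $|I|>32L$ sum to at most $e^{-16L/3}\le\eta$. Thus
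$$|\Phi(\nu_1',\dots,\nu_m')-\Phi_1|\le O(L\delta)\,\Phi_1+\eta.$$
Together with (8), this proves (c). ∎

## 4. Proof of Theorem 1

**Algorithm.**

1. Compute $\lambda$ as in Section 2.
2. Round each $\pi_i$ down to a stored measure, losing at most $2\eta$ per atom. These $n$ measures form level $0$.
3. While the current level has more than one measure:
   - Apply Lemma 7 to the whole level.
   - Pair up the resulting measures, and convolve each pair by enumerating all pairs of atoms.
   - Round the masses down to multiples of $\eta$. The results form the next level.
4. For the final measure $\nu$, output $e^{\Lambda(\lambda)}\int\varphi_T\,d\nu$.

**Few cells are occupied.** Call a random variable $V$ *$\sigma$-subgaussian* if $\mathbb Ee^{\theta(V-\mathbb EV)}\le e^{\theta^2\sigma^2/2}$ for all real $\theta$. We use four standard facts.

- A variable confined to an interval of length $2\sigma$ is $\sigma$-subgaussian (Hoeffding's lemma).
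- The sum of two independent $\sigma$-subgaussian variables is $\sqrt2\sigma$-subgaussian.
- The sum of a $\sigma$-subgaussian and a $\tau$-subgaussian variable is $(\sigma+\tau)$-subgaussian, even if they are dependent (Hölder's inequality).
- A $\sigma$-subgaussian $V$ satisfies $\Pr[|V-\mathbb EV|\ge r]\le2e^{-r^2/(2\sigma^2)}$.

**Lemma 8.** Each measure at level $h$ occupies $O(2^{h/2}L^{3/2})$ cells.

*Proof.* We show by induction that each such measure is pointwise at most the law of an integer random variable $Y$ for which $\lambda Y$ is $\sigma_h$-subgaussian. Here $\sigma_0=O(L)$ and $\sigma_{h+1}=\sqrt2(\sigma_h+1)$.

Since $\pi_i(x)\le2^Be^{-\lambda x}$, every stored atom at level $0$ has $0\le\lambda x\le O(L)$. Placing the missing mass at $0$ gives the base case.

Suppose $\nu$ is bounded by the law of $Y$, and let $\nu'$ be its sparsification. By Lemma 7(b), we can add mass to $\nu'$ to obtain a probability law with the same cell masses as $Y$. A variable $Y'$ with this law can be coupled with $Y$ so that the two always lie in the same cell. Then $|\lambda Y'-\lambda Y|\le1$, so $\lambda Y'$ is $(\sigma_h+1)$-subgaussian. Convolution multiplies this parameter by $\sqrt2$, and rounding down preserves the pointwise bound. This completes the induction.

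The recurrence gives $\sigma_h+4\le2^{h/2}(\sigma_0+4)$. Every stored atom $x$ has mass at least $2^{-L}$, so the tail bound gives $|\lambda x-\lambda\mathbb EY|\le2\sigma_h\sqrt L$. ∎

**Running time.** Steps 1 and 2 and the first sparsification cost $\tilde O(N)$. By Lemmas 7 and 8, a sparsified measure at level $h$ has $\tilde O(2^{h/2}/\varepsilon)$ atoms. One convolution therefore costs $\tilde O(2^h/\varepsilon^2)$, including sorting. Level $h$ has $n/2^{h+1}$ convolutions, which cost $\tilde O(n/\varepsilon^2)$ together. The next sparsification has the same cost bound. Summing over the $\log_2n$ levels gives $\tilde O(N+n/\varepsilon^2)$.

**Accuracy.** Removing mass $p$ from one measure changes $\Phi$ by at most $p$. The algorithm creates $(NL/\varepsilon)^{O(1)}$ atoms and has at most $L$ levels. By Lemma 7(c),
$$\left|\int\varphi_T\,d\nu-\Phi^*\right|\le O(L^2\delta)\,\Phi^*+(NL/\varepsilon)^{O(1)}\,2^{-L}.$$
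The first term is $O(\varepsilon/L)\,\Phi^*$. By (2), each term is at most $\varepsilon\Phi^*/4$ when $c$ is large enough. Finally, $O(L)$-bit floating-point arithmetic evaluates the output to relative error $\varepsilon/4$. By (1), the result lies in $(1\pm\varepsilon)F$.

**The second time bound.** Put $\delta'=\varepsilon/(Ln)$, and convolve the level-$0$ measures one at a time. After each convolution, round the masses down. Then, in each cell, move every atom to its anchor, using $\delta'$ in place of $\delta$.

By Lemma 6(b), the $n$ steps change $\Phi$ by a factor $(1\pm3\delta')^n=1\pm O(\varepsilon/L)$. The rounding losses are bounded as above.

On the scale $\lambda x$, anchoring moves any mass by at most $n\delta'\le1$ in total. The subgaussian tail bound for the partial sums then shows that the running measure occupies $\tilde O(\sqrt n)$ cells. After anchoring, each cell has $\tilde O(n/\varepsilon)$ atoms. Adding a variable with $N_i$ values costs $\tilde O(N_in^{1.5}/\varepsilon)$, for a total of $\tilde O(Nn^{1.5}/\varepsilon)$. ∎

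## 5. Integer knapsack: proof of Theorem 3

We may assume $w_i\ge1$ and $u_iw_i\le T$. Let $X_i$ be uniform on $\{0,w_i,\dots,u_iw_i\}$, so that the count is $F\prod_i(u_i+1)$. Put $B=\lceil\log_2(U+1)\rceil$, and define $L$ with $n$ in place of $N$.

Each $Z_i$ is a geometric sum. Repeated doubling evaluates it, and the corresponding tilted mean divided by $T$, to $O(L)$ bits in time $L^{O(1)}$. So $\lambda$ can be found in time $\tilde O(n)$. It remains to build level $0$ without listing the supports.

**An extension of Lemma 7.** Fix probability measures $\beta_v$ and measures $\gamma_v$ with $|\nu_v|+|\gamma_v|\le1$. Then Lemma 7(c) remains true if $\Phi$ is evaluated on $\nu_v*\beta_v+\gamma_v$ and $\nu'_v*\beta_v+\gamma_v$ in place of $\nu_v$ and $\nu_v'$. The algorithm is unchanged, and the proof changes in three places.

- In Step 2, with probability $|\nu_v|$ the $v$-th summand is $Y_v+R_v$, where $Y_v\sim\nu_v/|\nu_v|$ and $R_v\sim\beta_v$ are independent. Otherwise the summand is drawn from $\gamma_v$ or is $+\infty$, and $v$ counts in neither $K_G$ nor $K_H$. Apply (6) with $t$ equal to $T-R_v$ minus the other summands.
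- In Step 3, the bound that is uniform in $s$ is integrated against the convolution of $\beta_v$ with the other factors. This measure still has mass at most $1$.
- In Step 4, split the $v$-th factor into $\kappa_v*\beta_v$, which has mass $|\kappa_v|$, and the rest.

**Building level 0.** Fix an item with weight $w$, bound $u$ and tilted law $\pi$. Define the following measures.

- $\beta^j$ is the tilted uniform law on $\{0,w,\dots,(2^j-1)w\}$.
- $b^j$ is the tilted uniform law on $\{0,2^jw\}$.
- $\gamma^j$ is the restriction of $\pi$ to multiplicities at least $2^j\lfloor(u+1)/2^j\rfloor$.

Then $\beta^{j+1}=b^j*\beta^j$. The difference $\gamma^{j+1}-\gamma^j$ is either zero or the restriction of $\pi$ to $2^j$ consecutive multiplicities. So it equals $\xi^j*\beta^j$ for a measure $\xi^j$ with at most one atom, whose mass is a ratio of geometric sums. Hence every measure $\alpha$ satisfies
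$$\alpha*\beta^{j+1}+\gamma^{j+1}=(\alpha*b^j+\xi^j)*\beta^j+\gamma^j.\tag{9}$$

We represent the item by $\alpha*\beta^j+\gamma^j$ and store only $\alpha$. Initially $j=B+1$ and $\alpha=0$, which represents $\pi$ exactly. For $j=B,\dots,0$, do the following.

1. For every item, replace $\alpha$ by $\alpha*b^j+\xi^j$, rounded down to a stored measure with loss at most $2\eta$ per atom.
2. Apply Lemma 7 to the $n$ measures $\alpha$ together.

By (9) and the extension, each round has the same error bound as one level in Section 4. At the end, $\beta^0$ is the unit mass at $0$ and $\gamma^0=0$. So each item is represented by its $\alpha$ alone.

By Lemma 7(b), a sparsification satisfies $\alpha'\{\lambda x\ge z+1\}\le\alpha\{\lambda x\ge z\}$ for every $z$. After $r$ rounds, the represented measure therefore gives $\{\lambda x\ge z+r\}$ mass at most $\pi\{\lambda x\ge z\}\le2^Be^{-z}$. The same bound holds for $\alpha$, because $\beta^j$ is a probability law on nonnegative integers.

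There are $B+1\le L$ rounds, so all stored atoms satisfy $0\le\lambda x\le O(L)$. Each $\alpha$ thus has $\tilde O(1/\varepsilon)$ atoms throughout, and the construction costs $\tilde O(n/\varepsilon)$. The base case of Lemma 8 holds, and Section 4 completes the proof. ∎

## 6. Total variation distance: proof of Theorem 4

If all marginals agree, output $0$. Otherwise the distance $D$ is at least $2^{-2B}$, since two marginal probabilities differ by at least this much. Assume $1/\varepsilon$ is a power of two, and put $\tau=\varepsilon2^{-2B}\le\varepsilon D$.

The function $\chi(s)=\max(0,1-e^s)$ is nonincreasing and $1$-Lipschitz. For $x\sim P$, the variables $X_i=\ln(Q_i(x_i)/P_i(x_i))$ are independent, and
$$D=\mathbb E\chi(S),\qquad S=\sum_{i=1}^nX_i.$$
The finite values of $X_i$ lie in $[-B,B]$. Replace each value $-\infty$ by $-nB-\ln(1/\tau)$. This changes $\mathbb E\chi(S)$ by at most $\tau$.

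Next we turn this expectation into a tail probability. Cut each interval $[2^{-j-1},2^{-j}]\subseteq[\tau,1]$ into $1/\varepsilon$ equal parts. Together with $0$, the endpoints form a sequence $0=p_0<p_1<\dots<p_K=1$ with
$$K=O(\varepsilon^{-1}\log(1/\tau)),\qquad p_j\le(1+\varepsilon)p_{j-1}+\tau.$$
Let an independent variable $X_0$ take the value $-\ln(1-p_{j-1})$ with probability $p_j-p_{j-1}$, for $1\le j\le K$.

For $s\le0$ we have $\Pr[X_0+s\le0]=p_j$, where $p_{j-1}\le\chi(s)<p_j$. For $s>0$ this probability is $0$. So for all $s$,
$$\chi(s)\le\Pr[X_0+s\le0]\le(1+\varepsilon)\chi(s)+\tau.$$

Round every value of $X_0,\dots,X_n$ to a multiple of $\tau/(n+1)$, with error at most $\tau/(n+1)$. The probability that the rounded sum is at most $0$ lies between $\mathbb E\chi(S+\tau)$ and $(1+\varepsilon)\mathbb E\chi(S-\tau)+\tau$. It is therefore $(1\pm O(\varepsilon))D$.

After scaling, the values are integers. All values and probabilities have $O(B+\log(n/\varepsilon))$ bits, and the total support size is at most $qn+K$. Theorem 1 approximates this probability in time $\tilde O(qn+n/\varepsilon^2)$. Rescaling $\varepsilon$ by a constant completes the proof. ∎
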